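# A characterization of operator Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a function to be operator Lipschitz on the line or the circle, and more generally to be commutator Lipschitz on a closed subset of the plane. The condition involves no operators. It measures how well the function is approximated on annuli by functions $\alpha x+\beta/(x-z)+\mathrm{const}$. It follows from a two-sided estimate for the trace norm of the kernel $(f(x)-f(y))/(x-y)$ on $L^2(\mu)$, valid for every finite compactly supported measure $\mu$. We deduce that the inverse of a bi-Lipschitz operator Lipschitz function is operator Lipschitz, and we answer Problems 1, 3, 4 and 5 of Shulman, Todorov and Turowska on closable multipliers.

## 1. Introduction

### Previous results

Let $E\subset\mathbb C$ be closed and let $f:E\to\mathbb C$ be continuous. The *commutator Lipschitz* seminorm $\|f\|_{\mathrm{CL}(E)}$ is the least $c$ such that
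$$\|f(N)T-Tf(N)\|\le c\,\|NT-TN\|$$
for all bounded $T$ and all bounded normal $N$ with spectrum in $E$. If $E$ lies in the real line or the unit circle, it equals the *operator Lipschitz* seminorm. This is the least $c$ such that $\|f(A)-f(B)\|\le c\|A-B\|$ for self-adjoint, respectively unitary, $A,B$ with spectra in $E$. Put
$$Df(x,y)=\frac{f(x)-f(y)}{x-y}\quad(x\ne y),\qquad Df(x,x)=0 .$$
With absolute constants,
$$\|f\|_{\mathrm{CL}(E)}\asymp\|Df\|_{\mathfrak m},\tag{1}$$
where $\|\cdot\|_{\mathfrak m}$ is the supremum of the Schur multiplier norms of the finite submatrices. For these facts see [AP, Chapter III].

The problem of describing operator Lipschitz functions goes back to Krein, Birman and Solomyak. The main known results are the following; see the survey [AP].

- Lipschitz functions need not be operator Lipschitz (Farforovskaya), and $|x|$ is not (McIntosh, Kato). Differentiability everywhere is necessary (Johnson and Williams).
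- On the circle, membership in $B^1_{\infty,1}$ is sufficient. Membership in $B^1_{1,1}$, and a stronger condition of Carleson type, are necessary (Peller [P2]).
- More general sufficient conditions are due to Arazy, Barton and Friedman [ABF] and to Aleksandrov [A].
- Operator Lipschitz functions are exactly those for which the Lifshits–Krein trace formula holds [P3].
- In the Schatten norms with $1<p<\infty$, the Lipschitz condition suffices [PS].

The known equivalent conditions, such as (1) or a Hilbert space factorization of $Df$, are themselves operator-theoretic. To my knowledge, no necessary and sufficient condition on the regularity of $f$ was known.

### New results

An *annulus* is a set $A=A(c;r,R)=\{x\in\mathbb C:r\le|x-c|\le R\}$ with $0\le r<R<\infty$. Discs are included. For $t\ge1$ put $tA=A(c;r/t,tR)$. A family of annuli is *separated* if their doubles $2A$ are pairwise disjoint.

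Let $\mu$ be a finite positive Borel measure on $\mathbb C$ with compact support $X$, and let $K\in L^2(\mu\times\mu)$. For a Borel set $Y$ define
$$a(Y)=\inf_{\alpha,\beta,z\in\mathbb C}\left(\int_Y\!\int_Y\Big|K(x,y)-\alpha-\frac{\beta}{(x-z)(y-z)}\Big|^2d\mu(x)\,d\mu(y)\right)^{1/2}.$$
The subtracted kernel is the divided difference of $\alpha x-\beta/(x-z)$. For $n\ge1$ put
$$\sigma_n=\inf\Big\{\max_i a(2A_i):\ \text{the annuli }A_1,\dots,A_n\text{ cover }X\Big\},$$
$$\omega_n=\sup\Big\{\min_i a(Q_i):\ \text{the annuli }Q_1,\dots,Q_n\text{ are separated}\Big\}.$$
When $K=Df$ we write $\sigma_n(f,\mu)$ and $\omega_n(f,\mu)$.

**Theorem A.** *For every closed $E\subset\mathbb C$ and every continuous $f:E\to\mathbb C$,*
$$\|f\|_{\mathrm{CL}(E)}\asymp\|f\|_{\mathrm{Lip}}+\sup_\mu\sum_{n\ge1}\sigma_n(f,\mu)\asymp\|f\|_{\mathrm{Lip}}+\sup_\mu\sum_{n\ge1}\omega_n(f,\mu).$$
*The suprema are over finitely supported probability measures on $E$, and the constants are absolute. In particular, a function on the line or the circle is operator Lipschitz if and only if these quantities are finite.*

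Like the majorizing measure criterion for Gaussian processes, this criterion contains a supremum over measures. It comes from a theorem about each individual measure. We identify kernels with integral operators on $L^2(\mu)$, and write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms.

**Theorem B.** *Let $\mu$ be any finite compactly supported positive measure on $\mathbb C$. Let $K\in L^2(\mu\times\mu)$ agree off the diagonal with $Df$ for some Borel function $f$. Then, with absolute constants,*
$$\|K\|_1\asymp\|K\|_2+\sum_{n\ge1}\sigma_n\asymp\|K\|_2+\sum_{n\ge1}\omega_n .$$

For Lebesgue measure on the circle, the trace class criterion is Peller's theorem on Hankel operators [P1]. For Schatten class commutators with doubling measures see [H]. Related trace class problems, for kernels $g(\max(x,y))$ and for canonical systems, are treated in [AJPR] and [LRW].

The first application is an inverse function theorem.

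**Theorem C.** *Suppose that $\kappa|x-y|\le|f(x)-f(y)|\le\Lambda\kappa|x-y|$ on a closed set $E\subset\mathbb C$, where $\kappa>0$. Then*
$$\|f^{-1}\|_{\mathrm{CL}(f(E))}\le C_\Lambda\,\kappa^{-2}\,\|f\|_{\mathrm{CL}(E)} .$$

Problem 4 of [STT] asks whether the inverse of a real operator Lipschitz function on a compact interval, with $f'\neq0$ everywhere, is operator Lipschitz. By Theorem C this holds exactly when $\inf|f'|>0$, and in particular whenever $f\in C^1$.

This condition cannot be omitted. The function $x+x^2\sin(1/x)+2x^2$ is operator Lipschitz on $[0,1]$ by [AP, §1.1, Example 7]. Its derivative is positive everywhere, but its inverse is not even Lipschitz.

The last theorem answers Problems 1, 3 and 5 of [STT]. Its terminology is recalled in Section 8. Part (i) is elementary and independent of Theorem B.

**Theorem D.** (i) *Every w\*-closable multiplier is a local Schur multiplier.*

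(ii) *Let $N$ be a bounded normal operator on a separable Hilbert space, with scalar spectral measure $\mu$. For $f$ continuous on the spectrum of $N$, the following are equivalent:*

- (a) *$Df$ is a w\*-closable multiplier with respect to $\mu$;*
- (b) *the map $NT-TN\mapsto f(N)T-Tf(N)$ is weak\* closable;*
- (c) *for each $\varepsilon>0$ there is a Borel set $Y$ with $\mu(\mathbb C\setminus Y)<\varepsilon$, $Df\in L^2(Y\times Y)$ and $\sum_n\sigma_n(f,\mu|_Y)<\infty$.*

### Method and notation

The difficult half of Theorem B is the lower bound for $\|K\|_1$. Compression to diagonal blocks gives only $\sup_n n\omega_n\le\|K\|_1$. The improvement comes from a rigidity property of divided differences of low rank (Lemma 9), which we iterate in Section 5.

Several ideas are borrowed. Estimating singular values by adaptive approximation is due to Birman and Solomyak [BS]. Separated annuli come from the work of Korevaar and of Grigor'yan, Netrusov and Yau [GNY], and Lemma 5 is a variant of their decomposition. The counting in Lemma 3 is that of well-separated pair decompositions [CK]. Lemma 8 is a displacement rank estimate as in [BT].

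The letters $C,c$ in estimates denote positive absolute constants. We write $\|T\|_{Y\times Y'}$ for the norm in $L^2(Y\times Y',\mu\times\mu)$, and $\|T\|_Y=\|T\|_{Y\times Y}$. Let $s_j(T)$ be the singular values of $T$, and put
$$e_n(T)=\inf_{\operatorname{rank}T'\le n}\|T-T'\|_2=\Big(\sum_{j>n}s_j(T)^2\Big)^{1/2}.$$
We use the inequalities
$$\sum_{n<j\le n+p}s_j(T)\le\sqrt p\;e_n(T),\qquad \sum_{k\ge0}2^{k/2}e_{2^k}(T)\le C\|T\|_1.\tag{2}$$
The first is Cauchy–Schwarz. The second follows from $e_{2^k}\le\sum_{i\ge k}2^{i/2}s_{2^i}$.

## 2. Geometry of annuli

Write $c_Q,r_Q,R_Q$ for the centre and radii of an annulus $Q$, and $D(c,R)$ for a closed disc. The *hole* of $Q$ is $U_Q=\{|x-c_Q|<r_Q/2\}$.

Write $Q\prec Q'$ if $D(c_Q,2R_Q)\subset U_{Q'}$. In that case $r_{Q'}\ge4R_Q$. Annuli are connected, so two members of a separated family are either comparable under $\prec$ or have disjoint discs $D(c_Q,2R_Q)$.

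**Lemma 1.** *For each disc $D$ of radius $\delta$ there is a set $Z(D)$ of at most $C$ points with the following property. If $R_Q\ge\delta/10$ and $2Q$ meets $D$, then $2Q$ contains at least two points of $Z(D)$.*

*Proof.* A point of $2Q\cap D$ lies in a disc of diameter $\delta/10$ contained in $2Q\cap 2D$. Take the points in $2D$ of a square lattice of mesh $\delta/100$. ∎

**Lemma 2.** *For any annulus $A$, at most $C$ members of a separated family meet $A$ without being contained in $2A$.*

*Proof.* Such a member either meets $D(c_A,R_A)$ and has diameter at least $R_A$, or meets $D(c_A,r_A)$ and has diameter at least $r_A/2>0$. Apply Lemma 1 to these two discs and use the disjointness of the doubles. ∎

**Lemma 3.** *For any finite set $Z$, the set $X$ is covered by at most $C(|Z|+1)$ annuli $A$ with $|8A\cap Z|\le1$.*

*Proof.* We may assume $|Z|\ge2$. Enumerate $Z$ so that each $z_i$ is a point farthest from the set of its predecessors. Let $\delta_i$ be this distance, with $\delta_1=\infty$. The sequence $\delta_i$ is nonincreasing.

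If $z,z'\in Z$ and $t=|z-z'|>0$, then some $i$ satisfies
$$t/4\le\delta_i\le2t,\qquad |z_i-z|\le2t.\tag{3}$$
Indeed, each point of $Z$ is within $t/4$ of some $z_i$ with $\delta_i\ge t/4$. The two points so obtained from $z$ and $z'$ are distinct and at most $3t/2$ apart. Take the later one.

Cover each disc $D(z_i,2\cdot10^5\delta_i)$, $i\ge2$, by $C$ discs of radius $10^{-4}\delta_i$. Now fix $x\in X$. Let $d$ be its distance to the second nearest point of $Z$, and put $S=Z\cap D(x,100d)$ and $t=\operatorname{diam}S$.

Suppose $t\ge d/100$. Then (3) gives $i$ with $d/400\le\delta_i\le400d$ and $|x-z_i|\le500d$. So $x$ lies in one of the chosen discs $A$ of radius $10^{-4}\delta_i$. All points of $8A$ are at distance less than $d$ from $x$, so $|8A\cap Z|\le1$.

Suppose $t<d/100$. Then $t'=\operatorname{dist}(S,Z\setminus S)\ge98d$. Fix a point $z_S\in S$ depending only on $S$. Then $x\in A=A(z_S;10t,t'/10)$, and $8A$ misses $Z$. (If $S=Z$, use a fixed sufficiently large outer radius.) The sets $S\subset Z$ with $\operatorname{dist}(S,Z\setminus S)>\operatorname{diam}S$ are pairwise nested or disjoint. Hence at most $2|Z|$ annuli arise in this way. ∎

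Call a family of annuli *nondegenerate* if its outer radii are bounded away from zero.

**Lemma 4.** *Let $\mathcal B$ be a nondegenerate family whose separated subfamilies have at most $N$ members, where $N\ge1$. Then $X$ is covered by at most $C_0N$ annuli $A$ that meet $X$ and satisfy $4A\notin\mathcal B$. Here $C_0$ is absolute.*

*Proof.* Choose $Q_1,Q_2,\ldots\in\mathcal B$ successively with disjoint doubles. At each step take an available annulus whose outer radius is at most twice the infimum of the available outer radii. The process stops after at most $N$ steps.

For any $Q\in\mathcal B$ there is a first $i$ such that $2Q$ meets $2Q_i$, and then $R_Q\ge R_{Q_i}/2$. By Lemma 1, $2Q$ contains two points of $Z=\bigcup_iZ(D(c_{Q_i},2R_{Q_i}))$. Apply Lemma 3 to $Z$ and discard the annuli that miss $X$. ∎

**Lemma 5.** *Let $p,g\ge1$ be integers. If a finite separated family $\mathcal F$ of annuli meeting $X$ has at least $Cpg$ members, then there are $g$ separated annuli each containing at least $p$ members of $\mathcal F$.*

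*Proof.* Otherwise apply Lemma 4 to the family of annuli containing at least $p$ members of $\mathcal F$. This covers $X$ by at most $C_0g$ annuli $A$ such that $2A$ contains fewer than $p$ members. Lemma 2 gives $|\mathcal F|\le C_0g(p+C')$, a contradiction for large $C$. ∎

**Lemma 6.** *Let $0<\eta\le1/4$. A separated family with at least $\eta^{-C}$ members contains $Q_1,\dots,Q_4$ such that, for some point $z$,*
$$\sup_{x\in Q_i}|x-z|\le\eta\inf_{x\in Q_{i+1}}|x-z|\qquad(i=1,2,3).$$

*Proof.* Let $s$ be the least integer with $4^{1-s}\le\eta$. Suppose first that there is a $\prec$-chain of length $3s+1$, and let $z$ be the centre of its first member. On every later member $Q$ we have $r_Q/2\le|x-z|\le2R_Q$. Taking the first member and every $s$-th one after it proves the claim.

Otherwise at least a fraction $1/(3s)$ of the family forms an antichain. Let $S_4$ be the set of centres of its members. The pigeonhole principle gives $S_4\supset S_3\supset S_2\supset S_1$ with
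$$\operatorname{diam}S_i\le\tfrac\eta6\operatorname{diam}S_{i+1},\qquad |S_i|\ge c\eta^2|S_{i+1}|.$$
For large $C$ we have $|S_1|\ge2$. Choose $z\in S_1$ and $c_i\in S_i$ with $|c_i-z|\ge\frac12\operatorname{diam}S_i$. Let $Q_i$ be the member of the antichain centred at $c_i$. Since $z\notin D(c_i,2R_{Q_i})$, on $Q_i$ we have
$$\tfrac14\operatorname{diam}S_i\le|x-z|\le\tfrac32\operatorname{diam}S_i.$$
The claim follows. ∎

## 3. Loewner kernels

A *Loewner kernel on $Y$* is a function $K\in L^2(Y\times Y)$ such that $(x-y)K(x,y)=f(x)-f(y)$ almost everywhere, for some Borel $f$. It satisfies $K(x,y)=K(y,x)$.

A *Möbius kernel on $Y$* is either a constant or a kernel $\beta/((x-z)(y-z))$ belonging to $L^2(Y\times Y)$. It is a Loewner kernel of rank at most one.

A *model kernel* is a constant plus a Möbius kernel. Thus $a(Y)$ is the distance from $K$ to the model kernels on $Y$.

**Lemma 7.** *Let $T\in L^2(\mu\times\mu)$ and $\lambda>0$. For every annulus $Q$ of sufficiently small outer radius there is a constant $\alpha$ with $\|T-\alpha\|_Q<\lambda$.*

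*Proof.* For $p\in X$ take $\alpha=T(p,p)$ if $p$ is an atom, and $\alpha=0$ otherwise. By dominated convergence, $\|T-\alpha\|_{D(p,\delta)}\to0$ as $\delta\to0$. Now use the compactness of $X$. ∎

The set function $a$ is monotone. Lemma 2 gives $\omega_{Cn}\le\sigma_n$. Lemma 4 applies to $\{Q:a(Q)\ge\lambda\}$ for any $\lambda>\omega_n$, since this family is nondegenerate by Lemma 7. It gives $\sigma_{Cn}\le\omega_n$. Both sequences are nonincreasing and bounded by $\|K\|_2$. Hence
$$\|K\|_2+\sum\sigma_n\asymp\|K\|_2+\sum\omega_n.\tag{4}$$

**Lemma 8.** *Let $A$ be an annulus, $Y\subset A$ and $Y'\cap2A=\emptyset$. Let $K$ be a Loewner kernel on $Y\cup Y'$, and put $T=K1_{Y'\times Y}$. Then*
$$e_{4d}(T)\le2^{-d}\|T\|_2\quad(d=0,1,\dots),\qquad\|T\|_1\le4\|T\|_2 .$$

*Proof.* Assume $c_A=0$. Put $\psi=(y/x)^d$ where $|x|>2R_A$, and $\psi=(x/y)^d$ where $|x|<r_A/2$. Then $|\psi|\le2^{-d}$ on $Y'\times Y$. On each of the two parts, $(1-\psi)/(x-y)$ is a sum of $d$ products of a function of $x$ and a function of $y$. Multiplying by $f(x)-f(y)$ shows that $T-\psi T$ has rank at most $4d$. The trace norm estimate follows from (2). ∎

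The error $\psi T$ is supported in $Y'\times Y$. So when we apply Lemma 8 to blocks with disjoint column sets $Y$, the squares of the errors add.

**Lemma 9 (rigidity).** *Let $K$ be a Loewner kernel on $G$, and let $\mathcal F$ be a separated family of annuli contained in $G$. Suppose that*
$$K(x,y)=\langle u(x),v(y)\rangle+H(x,y),\qquad u,v:G\to\mathbb C^q .$$
*Let $\tau>0$ and $0<\varepsilon\le1/2$. Suppose that for all $Q,Q'\in\mathcal F$,*
$$\int_Q|u|^2d\mu\le\tau,\qquad\int_Q|v|^2d\mu\le\tau,\qquad\|H\|_{Q\times Q'}\le\varepsilon\tau .$$
*If $|\mathcal F|\ge\varepsilon^{-Cq^2}$, then $\|K-m\|_Q\le C\varepsilon\tau$ for some $Q\in\mathcal F$ and some Möbius kernel $m$ on $Q$.*

*Proof.* We may assume that $\tau=1$ and that all members of $\mathcal F$ have positive measure.

The $q\times q$ matrices $\Gamma_Q=\int_Qvv^*d\mu$ are positive and have trace at most $1$. Divide $\mathcal F$ into at most $(C/\varepsilon^2)^{q^2}$ classes, within each of which these matrices differ by at most $\varepsilon^2$ in operator norm. Apply Lemma 6 with $\eta=\varepsilon^2$ to the largest class. We obtain $Q_1,\dots,Q_4$, and may assume $z=0$. Let $K_{ij}$ be the restriction of $K$ to $Q_i\times Q_j$. Then $\|K_{ij}\|_2\le2$.

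Let $\Pi$ be an orthogonal projection in $L^2(Q_i)$, acting in the variable $x$. We have
$$\big\|\langle\Pi u(x),v(y)\rangle\big\|_{Q_i\times Q_j}^2=\int_{Q_i}\langle\Gamma_{Q_j}\Pi u,\Pi u\rangle\,d\mu,$$
and the right side varies by at most $\varepsilon^2$ with $j$. Therefore
$$\|\Pi K_{ii}\|_2\le\|\Pi K_{ij}\|_2+3\varepsilon\qquad\text{for all }j.\tag{5}$$

Put $\mu_j=\mu(Q_j)$ and $\nu_j=\int_{Q_j}|y|^{-2}d\mu$ for $j=2,3$. Since $\nu_3/\mu_3\le\varepsilon^4\nu_2/\mu_2$, one of the following cases holds.

*Case 1: $\mu_2\le\varepsilon^2\mu_3$.* On $Q_4\times Q_j$, $j=2,3$, put
$$K'_j=(1-y/x)K=\frac{f(x)-f(y)}x .$$
Then $\|K'_j-K_{4j}\|_2\le2\varepsilon^2$. Let $\Pi$ be the projection of $L^2(Q_4)$ onto the orthogonal complement of $1/x$. The kernel $\Pi K_j'=\Pi(f(x)/x)$ does not depend on $y$. Hence
$$\|\Pi K_2'\|_2=(\mu_2/\mu_3)^{1/2}\|\Pi K'_3\|_2\le3\varepsilon .$$
By (5), $\|\Pi K_{44}\|_2\le C\varepsilon$. By symmetry the same holds when $\Pi$ acts in $y$. So $K_{44}$ is within $C\varepsilon$ of a multiple of $1/(xy)$.

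*Case 2: $\nu_3\le\varepsilon^2\nu_2$.* On $Q_1\times Q_j$, $j=2,3$, put
$$K_j'=(1-x/y)K=\frac{f(y)-f(x)}y.$$
Again $\|K_j'-K_{1j}\|_2\le2\varepsilon^2$. Let $\Pi$ be the projection of $L^2(Q_1)$ onto the orthogonal complement of the constants. Then $\Pi K_j'=-(\Pi f)(x)/y$, so
$$\|\Pi K_3'\|_2=(\nu_3/\nu_2)^{1/2}\|\Pi K_2'\|_2\le3\varepsilon .$$
By (5) and symmetry, $K_{11}$ is within $C\varepsilon$ of a constant. ∎

## 4. Trees of annuli and the upper bound

A *tree* consists of finite sets $V_0=\{o\},V_1,V_2,\dots$ and annuli $A_v$, subject to two conditions.

- For each $k$, the annuli $A_v$, $v\in V_k$, cover $X$.
- Each $v\in V_k$, $k\ge1$, has a parent $v'\in V_{k-1}$ with $4A_v\subset2A_{v'}$.

Write $X_v=4A_v$. Suppose that a kernel $\rho_v$ on $X_v\times X_v$ is given for each $v$.

Fix $k$ and disjoint Borel sets $Y_v\subset2A_v$, $v\in V_k$. For a vertex $w$ of lower level, let $Y_w$ be the union of the sets $Y_v$ over its descendants in $V_k$. Then $Y_w\subset2A_w$, and the sets at each level are disjoint. Telescoping gives
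$$\rho_o1_{X_o\times Y_o}=\sum_{v\in V_k}\rho_v1_{X_v\times Y_v}+\sum_{j=1}^k\sum_{v\in V_j}\Big[(\rho_{v'}-\rho_v)1_{X_v\times Y_v}+\rho_{v'}1_{(X_{v'}\setminus X_v)\times Y_v}\Big].\tag{6}$$
If $\rho_{v'}$ is a Loewner kernel, Lemma 8 applies to the last term with $A=2A_v$.

**Lemma 10.** *Let $M$ be a sufficiently large integer. For $k\ge1$ let $\mathcal B_k$ be a nondegenerate family whose separated subfamilies have at most $M^k$ members. Then there is a tree with $|V_k|\le2C_0M^k$ and $X_v\notin\mathcal B_k$ for all $v\in V_k$, $k\ge1$.*

*Proof.* Let $A_o$ be a disc containing $X$. Given $V_{k-1}$, add to $\mathcal B_k$ all annuli that meet $X$ and lie in no $2A_w$, $w\in V_{k-1}$. The enlarged family is nondegenerate. By Lemma 2, its separated subfamilies have at most $M^k+C|V_{k-1}|\le2M^k$ members. Apply Lemma 4. ∎

**Proof of the upper bound in Theorem B.** Suppose $\sum\omega_n<\infty$. Fix $M$ as in Lemma 10 and $\delta>0$. Put
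$$\lambda_0=\|K\|_2,\qquad\lambda_k=\omega_{M^k}+\delta M^{-2k}\quad(k\ge1).$$
Apply Lemma 10 to $\mathcal B_k=\{Q:a(Q)\ge\lambda_k\}$. For $v\in V_k$ choose a model kernel $\gamma_v$ with $\|K-\gamma_v\|_{X_v}\le\lambda_k$, taking $\gamma_o=0$.

Use (6) with $\rho_v=K-\gamma_v$ and with sets $Y_v$ that partition $X$. The kernel $\rho_{v'}-\rho_v$ has rank at most $4$. Together with Lemma 8, this shows that each bracket at level $j$ has trace norm at most $C(\lambda_{j-1}+\lambda_j)$.

The first sum in (6) has Hilbert–Schmidt norm at most $CM^{k/2}\lambda_k$, which tends to zero. By lower semicontinuity of the trace norm,
$$\|K\|_1\le C\sum_{k\ge0}M^k\lambda_k\le C\Big(\|K\|_2+\sum\omega_n+\delta\Big).$$
Let $\delta\to0$. ∎

## 5. Decomposition of a trace class Loewner kernel

**Proposition 11.** *Let $M=2^L$, where $L$ is an integer exceeding a suitable absolute constant. Let $K\neq0$ be a trace class Loewner kernel on $X$. Then there are a tree with $|V_k|\le M^k$, Möbius kernels $m_v$ on $X_v$ for $v\ne o$, and numbers $\lambda_k$, such that the kernels*
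$$\rho_o=K,\qquad\rho_v=\rho_{v'}-m_v$$
*satisfy*
$$\|\rho_v\|_{X_v}\le\lambda_k\quad(v\in V_k),\qquad\sum_{k\ge0}M^k\lambda_k\le CM\|K\|_1 .$$

*Proof.* All constants in this proof are independent of $L$. Define
$$S_0=\|K\|_2,\qquad S_{k+1}=\tfrac12S_k+M^{1+k/2}e_{M^k}(K),\qquad\lambda_k=S_kM^{-k}.$$
By (2), $\sum S_k\le CM\|K\|_1$.

Start with a disc $A_o\supset X$, and suppose that levels $0,\dots,k$ have been constructed. Write
$$n=M^k,\qquad S=S_{k+1},\qquad\lambda=\lambda_{k+1}=\frac S{Mn},\qquad h=\frac S{\sqrt n},\qquad g=Ln .$$
The recursion gives $e_n(K)\le h/M$ and $S_j\le2^{k+1-j}S$ for $j\le k$. Hence
$$\Big(\sum_{v\in V_j}\|\rho_v\|_{X_v}^2\Big)^{1/2}\le S_jM^{-j/2}\le2M^{k-j}h\qquad(0\le j\le k).\tag{7}$$

Call an annulus $Q$ meeting $X$ *good* if there are $w\in V_k$ and a Möbius kernel $m$ on $Q$ such that
$$Q\subset2A_w,\qquad\|\rho_w-m\|_Q\le\lambda.$$
Call it *bad* otherwise. By Lemma 7 the bad annuli form a nondegenerate family. If its separated subfamilies have at most $Mn/C_0$ members, Lemma 4 constructs level $k+1$. So suppose that $\mathcal F$ is a finite separated family of more than $Mn/C_0$ bad annuli. We derive a contradiction.

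**Step 1: grouping.** By Lemma 5 there are $2g$ separated annuli, each containing at least $p=\lfloor cM/L\rfloor$ members of $\mathcal F$. By Lemma 2, all but $Cn\le g$ of them lie in some $2A_w$, $w\in V_k$. We thus obtain separated annuli
$$G_i\subset2A_{w(i)},\qquad i=1,\dots,g,$$
each containing $p$ chosen members of $\mathcal F$. Put $G=\bigcup G_i$ and consider the block diagonal kernel
$$T=\sum_{i=1}^g\rho_{w(i)}1_{G_i\times G_i}.$$
By (7), $\|T\|_2\le2h$.

**Step 2: the singular values of $T$ decay exponentially.** We claim that, for an absolute integer $C_1$,
$$e_{C_1gd}(T)\le C2^{-d}h\qquad(d=0,1,\dots,L).\tag{8}$$
The case $d=0$ was just noted, so let $d\ge1$. Apply (6) with $Y_w=\bigcup_{w(i)=w}G_i$ for $w\in V_k$, and restrict the rows to $G$. Solving for $T$ expresses it as a signed sum of three kinds of terms.

*The kernel $K1_{G\times G}$.* It is approximated in Hilbert–Schmidt norm with rank $n$ and error at most $h/M$.

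*The $g$ blocks $\rho_{w(i)}1_{((G\cap X_{w(i)})\setminus G_i)\times G_i}$.* The set $G\setminus G_i$ misses $2G_i$, and the column sets are disjoint. By Lemma 8 and (7), the sum of these blocks is approximated with rank $4dg$ and error at most $2^{1-d}h$.

*The brackets in (6) at levels $j=1,\dots,k$.* Each $\rho_{v'}-\rho_v=m_v$ has rank at most one. The remaining blocks at level $j$ have disjoint column sets. By (7) at level $j-1$, their sum has Hilbert–Schmidt norm at most $2M^{k-j+1}h$. Apply Lemma 8 to each block with $d_j=2L(k-j+1)$. Level $j$ is then approximated with rank $M^j(1+4d_j)$ and error at most $2M^{-(k-j+1)}h$. Summing over $j$ gives rank at most $CLn=Cg$ and error at most $4h/M$.

Since $1/M\le2^{-d}$, these three estimates prove (8).

**Step 3: one group has small rank.** Take a singular value decomposition of each diagonal block of $T$, and order all the resulting terms by decreasing singular value. Let $d_*=\lceil\log_2L\rceil$. Write $T=T_1+T_2+T_3$, where $T_1$ consists of the first $C_1gd_*$ terms and $T_1+T_2$ of the first $C_1gL$ terms. Since $\sqrt g\,h=\sqrt L\,S$, inequalities (2) and (8) give
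$$\|T_1\|_1\le C\sqrt L\,S,\qquad\|T_2\|_1\le\frac{CS}{\sqrt L},\qquad\|T_3\|_2\le\frac{Ch}M .$$

For $\ell=1,2$ the decomposition gives $T_\ell(x,y)=\langle u_\ell(x),v_\ell(y)\rangle$, with one coordinate for each term. We may arrange that the measure $\theta_\ell=(|u_\ell|^2+|v_\ell|^2)\mu$ has mass $2\|T_\ell\|_1$.

Each coordinate is supported in a single $G_i$. By averaging over $i$, there is a $G_i$ that supports at most $q=5C_1d_*$ terms of $T_1$ and satisfies
$$\theta_1(G_i)\le\frac{C\sqrt L\,S}g,\qquad\theta_2(G_i)\le\frac{CS}{g\sqrt L},\qquad\|T_3\|_{G_i}\le\frac{Ch}{M\sqrt g}=\frac{C\lambda}{\sqrt L}.$$
We have $S/(pg)\le C\lambda$. Averaging again, at least half of the $p$ chosen annuli $Q\subset G_i$ satisfy
$$\theta_1(Q)\le C\sqrt L\,\lambda,\qquad\theta_2(Q)\le C\lambda/\sqrt L .$$
For any two such annuli $Q,Q'$, possibly equal,
$$\|T_2+T_3\|_{Q\times Q'}\le C\lambda/\sqrt L .$$

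**Step 4: rigidity.** On $G_i\times G_i$ the kernel $T$ equals the Loewner kernel $\rho_{w(i)}$. Apply Lemma 9 with
$$H=T_2+T_3,\qquad\tau=C\sqrt L\,\lambda,\qquad\varepsilon=1/L.$$
The lemma requires $L^{Cq^2}\le\exp(C(\log L)^3)$ annuli. We have at least $p/2\ge c2^L/L$, which is enough for large $L$.

We obtain a bad annulus $Q\subset2A_{w(i)}$ and a Möbius kernel $m$ with
$$\|\rho_{w(i)}-m\|_Q\le C\lambda/\sqrt L\le\lambda,$$
provided $L$ is large. This contradicts the badness of $Q$. ∎

## 6. The lower bound and Theorem A

Proposition 11 approximates $K$ at level $k$ by a sum of $k$ Möbius kernels. On most annuli of a separated family, we now replace this sum by a single model kernel.

**Proof of the lower bound in Theorem B.** We may assume $0<\|K\|_1<\infty$. Take the tree of Proposition 11, with $M$ a large absolute constant.

For $w\in V_j$, $j\ge1$, write $|w|=j$. If $m_w=\beta_w/((x-z_w)(y-z_w))$, define the measure
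$$d\nu_w=|\beta_w|\,|x-z_w|^{-2}1_{X_w}\,d\mu .$$
If $m_w$ is constant, put $\nu_w=0$. In the first case $\|m_w\|_Y=\nu_w(Y)$ for $Y\subset X_w$. Since $m_w=\rho_{w'}-\rho_w$,
$$\sum_w\nu_w(\mathbb C)\le\sum_{j\ge1}M^j(\lambda_{j-1}+\lambda_j)\le C\|K\|_1.\tag{9}$$
Let $Z_j$ be the set of poles $z_w$ with $|w|\le j$. Then $|Z_j|\le2M^j$.

Put $N_k=bM^k$, where $b$ is a large absolute integer. For $k\ge1$ choose a separated family $\mathcal F_k$ of $N_k$ annuli with $a(Q)\ge\frac12\omega_{N_k}$. If $\omega_{N_k}=0$, take $\mathcal F_k=\emptyset$ instead. All the chosen annuli meet $X$.

Discard $Q\in\mathcal F_k$ in each of the following cases.

1. *$Q$ lies in no $2A_v$, $v\in V_k$.* By Lemma 2 this removes at most $CM^k$ annuli.

2. *$2Q$ meets $Z_k$.* This removes at most $2M^k$ annuli.

3. *For some $j\le k$, $\operatorname{diam}(Z_j\cap U_Q)>2^{j-k}r_Q$.* Fix $j$. The nonempty sets $Z_j\cap U_Q$ are pairwise nested or disjoint, so at most $2|Z_j|$ different sets occur. The annuli giving the same set, of diameter $t$, form a $\prec$-chain. Those discarded have $t\le r_Q<2^{k-j}t$, so there are at most $k-j+1$ of them. In total we remove at most $\sum_{j\le k}4M^j(k-j+1)\le CM^k$ annuli.

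4. *$Q$ meets some $Q'\in\mathcal F_j$, $j<k$, with $\frac12\le R_Q/R_{Q'}\le2$.* By Lemma 1 this removes at most $C\sum_{j<k}N_j\le C'N_k/M$ annuli.

The constants in these four counts do not depend on $M$ or $b$. For large $M$ and $b$, the remaining family $\mathcal F_k'$ therefore contains at least half of $\mathcal F_k$.

Let $Q\in\mathcal F_k'$, and choose $v\in V_k$ with $Q\subset2A_v$. On $Q\times Q$ we have
$$K=\rho_v+\sum_wm_w,$$
where $w$ runs over $v$ and its ancestors other than $o$. By rule 2, each pole $z_w$ lies either outside $D(c_Q,2R_Q)$ or in $U_Q$.

Suppose $z_w$ lies outside. For $x\in Q$ we have
$$|x-z_w|\ge R_Q,\qquad\Big|\frac{x-z_w}{c_Q-z_w}-1\Big|\le\frac{R_Q}{|c_Q-z_w|}\le\frac12 .$$
Replace $m_w$ by the constant $\beta_w/(c_Q-z_w)^2$. The error in $L^2(Q\times Q)$ is at most
$$\frac{3R_Q}{|c_Q-z_w|}\,\nu_w(Q)\le C\int_{Q\cap\{|x-z_w|\ge R_Q\}}\frac{R_Q}{|x-z_w|}\,d\nu_w(x).$$

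For the poles in $U_Q$, take the least $j$ with $Z_j\cap U_Q\neq\emptyset$ and fix a point $z_Q$ in this set. By rule 3, every $z_w\in U_Q$ satisfies $|z_w-z_Q|\le2^{|w|-k}r_Q$. Also $|x-z_Q|\ge r_Q/2$ on $Q$. So moving the pole of $m_w$ to $z_Q$ causes an error of at most $C2^{|w|-k}\nu_w(Q)$.

After these replacements, $\sum m_w$ has become a model kernel. Hence
$$a(Q)\le\lambda_k+C\sum_{1\le|w|\le k}\bigg(2^{|w|-k}\nu_w(Q)+\int_{Q\cap\{|x-z_w|\ge R_Q\}}\frac{R_Q}{|x-z_w|}\,d\nu_w\bigg).$$

Sum this over $Q\in\mathcal F_k'$ and over $k$. For fixed $w$, the first terms in the parentheses add up to at most $2\nu_w(\mathbb C)$. The same is true of the second terms. Indeed, by disjointness and rule 4, the surviving annuli that contain a given $x$ have outer radii differing pairwise by a factor of at least $2$. Using (9), we get
$$\frac14\sum_{k\ge1}N_k\omega_{N_k}\le\sum_{k\ge1}N_k\lambda_k+C\sum_w\nu_w(\mathbb C)\le C\|K\|_1 .$$
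Since $\omega_n$ is nonincreasing and at most $\|K\|_2\le\|K\|_1$, it follows that $\sum\omega_n\le C\|K\|_1$. Together with (4) and Section 4, this proves Theorem B. ∎

**Proof of Theorem A.** By duality, the Schur multiplier norm of a finite matrix $T$ is the supremum of the trace norms of $(\xi_xT(x,y)\eta_y)$ over unit vectors $\xi,\eta$. Taking $\mu\{x\}=(|\xi_x|^2+|\eta_x|^2)/2$ gives
$$\sup_\mu\|T\|_1\le\|T\|_{\mathfrak m}\le2\sup_\mu\|T\|_1,\tag{10}$$
where $\mu$ runs over finitely supported probability measures and the trace norm is taken on $L^2(\mu)$. For each such measure,
$$\|Df\|_2\le\|f\|_{\mathrm{Lip}}\le\|f\|_{\mathrm{CL}(E)}.$$
Now combine (1), (10) and Theorem B. ∎

Changing $Df$ on the diagonal by a bounded function changes these trace norms by at most its supremum. So for differentiable $f$ one may equally use $Df(x,x)=f'(x)$ in Theorem A.

## 7. Proof of Theorem C

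By scaling, assume $\kappa=1$. Let $\mu$ be a probability measure with finite support $X\subset E$. Let $K$ equal $Df$ off the diagonal and $1$ on it, so that $1\le|K|\le\Lambda$. Off the diagonal,
$$1/K(x,y)=D(f^{-1})(f(x),f(y)).$$
By (1) and (10), it suffices to prove
$$\|1/K\|_1\le C_\Lambda\|K\|_1.\tag{11}$$
Note that $\|K\|_1\ge\|K\|_2\ge1$.

Call a model kernel $\gamma$ *tame on $Y$* if $\|\gamma-\alpha_0\|_{\mathfrak m}\le1/4$ on $(Y\cap X)^2$ for some constant $\alpha_0$ with $|\alpha_0|\ge1/2$. The Neumann series then gives $\|1/\gamma\|_{\mathfrak m}\le4$ there. Define $\tilde a$ and $\tilde\omega_n$ like $a$ and $\omega_n$, using only tame model kernels. The choice $\gamma=1$ shows that
$$\tilde a(Q)\le2\Lambda\,\mu(Q).\tag{12}$$

**Step 1: $\sum\tilde\omega_n\le C_\Lambda\|K\|_1$.** Suppose that $\|K-\gamma\|_{2A}\le\lambda$ for an annulus $A$ and a model kernel $\gamma$. We show that, in any separated family, all but $C_\Lambda$ of the members $Q\subset2A$ satisfy $\tilde a(Q)\le8\Lambda\lambda$. By Lemma 2 this gives $\tilde\omega_{C_\Lambda n}\le8\Lambda\sigma_n$, and Theorem B then completes the step.

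Write $\gamma(x,y)=\alpha+t(x)t(y)$ with $t(x)=\sqrt\beta/(x-z)$, and put
$$W=\{x\in X\cap2A:|\gamma(x,x)|\le3\Lambda\}.$$

*Annuli that miss $W$.* Put $\varphi=(\sqrt\alpha+it)/\sqrt2$ and $\psi=(\sqrt\alpha-it)/\sqrt2$. Then $\gamma(x,y)=\varphi(x)\psi(y)+\psi(x)\varphi(y)$. For $x,y\in Q\cap X$ we get
$$\frac{\gamma(x,y)^2}{\gamma(x,x)\gamma(y,y)}=\frac{\xi+2+\xi^{-1}}4,\qquad\xi=\frac{(\varphi/\psi)(x)}{(\varphi/\psi)(y)} .$$
Divide $Q\cap X$ into four parts according to the quadrant containing $\varphi/\psi$. Within each part $\operatorname{Re}\xi\ge0$, so $|\gamma|\ge3\Lambda/\sqrt2$ and $|K-\gamma|\ge1$. Each part therefore has mass at most $\lambda$. So $\mu(Q)\le4\lambda$, and (12) applies.

*Annuli that meet $W$.* We claim that $W$ is covered by $C_\Lambda$ annuli $B$ such that, on $2B$, the kernel $\gamma$ is within $1/4$ of a constant in Schur norm. This is clear if $\beta=0$. Otherwise we use the bound
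$$\|t(x)t(y)-t(x_0)^2\|_{\mathfrak m}\le2\sup|t|\,\sup|t-t(x_0)|,$$
valid on any set containing $x_0$.

- If $|\alpha|\le12\Lambda$, then $|x-z|^2\ge|\beta|/(15\Lambda)$ on $W$. The part of $W$ where $|x-z|\ge4|\beta|^{1/2}$ lies in one annulus on whose double $|t|\le1/2$. Cover the rest by $C_\Lambda$ discs of radius $c_\Lambda|\beta|^{1/2}$ centred in $W$, with $c_\Lambda$ small.
- If $|\alpha|>12\Lambda$, let $\zeta^2=-\beta/\alpha$. Then $W$ lies within distance $4\Lambda|\zeta|/|\alpha|<|\zeta|/3$ of the two points $z\pm\zeta$. Cover it by $C_\Lambda$ discs of radius $c|\zeta|/|\alpha|$ centred in $W$. On their doubles, $|t|\le2|\alpha|^{1/2}$ and $t$ varies by at most $Cc|\alpha|^{-1/2}$. Take $c$ small.

This proves the claim. By Lemma 2, all but $C_\Lambda$ of the members $Q$ that meet $W$ lie in some $2B$. If the corresponding constant has modulus at least $1/2$, then $\gamma$ is tame on $Q$ and $\tilde a(Q)\le\lambda$. Otherwise $|K-\gamma|\ge1/4$ on $(Q\cap X)^2$. Then $\mu(Q)\le4\lambda$, and (12) applies.

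**Step 2: separated blocks of $1/K$.** Let $Y,Y'\subset X$ satisfy $Y\subset D(c,R)$ and $Y'\subset\{|x-c|\ge2R\}$. Divide $Y$ into $C_\Lambda$ pieces of diameter at most $R/(2\Lambda)$. For $x\in Y'$ and $y,y_0$ in one piece,
$$\frac1{K(x,y)}=\frac{(x-y_0)-(y-y_0)}{f(x)-f(y_0)}\sum_{j\ge0}\Big(\frac{f(y)-f(y_0)}{f(x)-f(y_0)}\Big)^j .$$
Here $|f(x)-f(y_0)|\ge|x-y_0|\ge R$ and $|f(y)-f(y_0)|\le R/2$. So for fixed $y_0$ this kernel has Schur norm at most $3$. By the symmetry of $K$, it follows that $\|1/K\|_{\mathfrak m}\le C_\Lambda$ on every rectangle of the kind in Lemma 8.

**Step 3: summation.** Put $\lambda_0=2\Lambda$ and $\lambda_k=\tilde\omega_{M^k}+M^{-2k}$. The families $\{Q:\tilde a(Q)\ge\lambda_k\}$ are nondegenerate, because $\tilde a(Q)=0$ when $|Q\cap X|\le1$. Lemma 10 gives a tree and model kernels $\gamma_v$, tame on $X_v$, with $\gamma_o=1$ and
$$\|K-\gamma_v\|_{X_v}\le\lambda_k\qquad(v\in V_k).$$
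Apply (6) with sets $Y_v$ partitioning $X$ and with $\rho_v=1/K-1/\gamma_v$. We have
$$\rho_{v'}-\rho_v=\frac{\gamma_{v'}-\gamma_v}{\gamma_v\gamma_{v'}},\qquad\rho_{v'}=\frac{\gamma_{v'}-K}{K\gamma_{v'}} .$$
The first numerator has rank at most $4$, and Lemma 8 applies to the second. By tameness and Step 2, division by the denominators increases the trace norms of the relevant blocks by a factor of at most $C_\Lambda$. So each bracket at level $j$ has trace norm at most $C_\Lambda(\lambda_{j-1}+\lambda_j)$.

Since $|\rho_v|\le4|K-\gamma_v|$, the first sum in (6) tends to zero in Hilbert–Schmidt norm. Therefore
$$\|1/K-1\|_1\le C_\Lambda\sum_kM^k\lambda_k\le C_\Lambda\|K\|_1,$$
which proves (11). ∎

## 8. Proof of Theorem D

Let $\varphi$ be a measurable function on a product of two standard measure spaces. Following [STT], $\varphi$ is *w\*-closable* if the map $k\mapsto\varphi k$, defined on the kernels with $k,\varphi k\in L^2$, is closable in the weak\* topology of bounded operators.

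A set is *marginally null* if it lies in the union of two strips whose bases are null sets. The function $\varphi$ is a *local Schur multiplier* if it is a Schur multiplier on each of countably many measurable rectangles that cover the product up to a marginally null set.

We use three results of [STT].

- Local Schur multipliers are exactly the functions equal almost everywhere to $\langle u(x),v(y)\rangle$, with $u,v$ measurable and $\ell^2$-valued (Theorem 3.6).
- Local Schur multipliers are w\*-closable (Corollary 4.5).
- If $\varphi$ is w\*-closable, there is a countable covering family of rectangles on each of which $\varphi=t/s$ almost everywhere. Here $t,s$ are trace class kernels, represented pointwise as inner products, and $s\neq0$ on the rectangle outside a marginally null set (Lemma 4.3).

**(i)** Write $s(x,y)=\langle u(x),v(y)\rangle$. Suppose that $\xi_0,\eta_0\in\ell^2$ and $\langle\xi_0,\eta_0\rangle\ne0$. On a product $U\times V$ of sufficiently small balls about $\xi_0$ and $\eta_0$, the kernel
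$$\langle\xi,\eta\rangle-\langle\xi_0,\eta_0\rangle=\langle\xi-\xi_0,\eta\rangle+\langle\xi_0,\eta-\eta_0\rangle$$
has Schur norm at most $\frac12|\langle\xi_0,\eta_0\rangle|$. By the Neumann series, $1/s$ is a Schur multiplier on $u^{-1}(U)\times v^{-1}(V)$.

By separability, countably many such rectangles cover $\{s\ne0\}$. Since $t$ is a local Schur multiplier, intersecting the covering families shows that $\varphi$ is one too.

**(ii)** By (i), condition (a) says that $Df$ is a local Schur multiplier. Equivalently,
$$Df(x,y)=\sum_iu_i(x)v_i(y)\quad\text{a.e.},\qquad\sum_i(|u_i|^2+|v_i|^2)<\infty\quad\text{a.e.}$$
When this holds, let $Y_n$ be the set where the last sum is at most $n$.

*(a)⇒(c).* The kernel $Df$ is trace class on $L^2(Y_n,\mu)$, and $\mu(\mathbb C\setminus Y_n)\to0$. Apply Theorem B.

*(c)⇒(a).* By Theorem B, $Df$ is trace class, and hence a local Schur multiplier, on each square $Y\times Y$ given by (c). By the Borel–Cantelli lemma, the squares for $\varepsilon=2^{-j}$, $j\ge1$, cover the product up to a marginally null set.

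*(a)⇒(b).* Let $P_n$ be the spectral projection of $N$ for $Y_n$. The map
$$\Psi_n(T)=\sum_i(u_i1_{Y_n})(N)\,T\,(v_i1_{Y_n})(N)$$
is weak\* continuous. The identity $P_n[f(N),T]P_n=\Psi_n([N,T])$ holds for Hilbert–Schmidt $T$ by the spectral theorem, and hence for all bounded $T$. If $[N,T_\iota]\to0$ and $[f(N),T_\iota]\to B$ weak\*, then $P_nBP_n=0$ for all $n$. So $B=0$.

*(b)⇒(a).* On some reducing subspace, $N$ is multiplication by $x$ on $L^2(\mu)$. Suppose that $k_\iota$ and $Df\cdot k_\iota$ are $L^2$ kernels tending weak\* to $0$ and $B$ respectively.

Removing the diagonal entries at the atoms of $\mu$ is a weak\* continuous operation, and it does not change $Df\cdot k_\iota$. So we may assume that each $k_\iota$ vanishes on the diagonal.

Let $T_\delta$ have kernel $k_\iota1_{\{|x-y|>\delta\}}/(x-y)$. As $\delta\to0$, the pair $([N,T_\delta],[f(N),T_\delta])$ tends to $(k_\iota,Df\cdot k_\iota)$ in Hilbert–Schmidt norm. Thus $(0,B)$ lies in the weak\* closure of the graph in (b), and $B=0$. ∎

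**Remark.** Corollary 6.4 of [STT] states that $Df$ is a local Schur multiplier if and only if $f$ is operator Lipschitz near $\mu$-almost every point. The "only if" part is false, so that condition cannot replace (c).

For example, let $\mu$ be Lebesgue measure and $f=\operatorname{dist}(\cdot,F)$, where $F$ is a Cantor set of positive measure. Then $Df$ is almost everywhere constant on $F\times F$ and on the square of each interval where $f$ is affine. It is a Schur multiplier on products of disjoint compact intervals [STT, Lemma 6.2]. Hence it is a local Schur multiplier, although $f$ has corners arbitrarily near every point of $F$.
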